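\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\half}{\tfrac12}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill //\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{THE FILTERED DERIVATIVE FLOW AND THE FUNDAMENTAL GROUP IN ALMOST
NON-NEGATIVE BAKRY--\'EMERY CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kapovitch and Wilking proved that the fundamental group of a compact
$n$-manifold of almost non-negative Ricci curvature has a nilpotent subgroup
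whose index is bounded in terms of $n$. We prove this with $\Ric$ replaced by
the Bakry--\'Emery tensor $\Ric-2\nabla A$. The vector field $A$ is arbitrary,
and the constants depend only on $n$. In particular the first Betti number is
at most $n$, and in each dimension $n\ge4$ there are compact manifolds with
finite fundamental group on which this tensor is never positive. The main tool
is a logarithmic Sobolev inequality obtained by conditioning the derivative of
a stochastic flow on the end point of the path. No volume comparison or theory
of limit spaces is used.
\end{abstract}

\section{Introduction and Notations}

{\bf A.} Let $M$ be a compact connected Riemannian manifold of dimension $n$
and let $A$ be a smooth vector field on $M$. Take an equation
\begin{equation}\label{sde}
dx_t=X(x_t)\circ dB_t+A(x_t)dt
\end{equation}
which induces the given metric and whose Le Jan--Watanabe connection is the
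Levi-Civita connection, for instance a gradient Brownian system with drift $A$.
Its generator is $\half\Delta+A$. Write $P_t$ for the semigroup and $\xi_t$ for
the solution flow. By Elworthy and Yor \cite{EY} and Elworthy, Le Jan and Li
\cite[Theorem 3.2]{ELL}, the conditional expectation of $T\xi_t(v)$ given the
path $x_\cdot$ is the solution $W_tv$ of
\begin{equation}\label{W}
\frac{D}{dt}W_tv=-\half\Ric^\#(W_tv)+\nabla A(W_tv),\qquad W_0v=v .
\end{equation}
Thus $\frac d{dt}|W_tv|^2=-\Ric_A(W_tv,W_tv)$, where
$$\Ric_A(v,v)=\Ric(v,v)-2\langle\nabla A(v),v\rangle$$
is the {\it Bakry--\'Emery tensor}. For $A=-\half\nabla f$ it is
$\Ric+{\rm Hess}f$.

If $\Ric_A>0$ then $W_t$ decays exponentially. This gives the Bochner theorem
$H^1(M;\R)=0$ of \cite[Corollary 3.3]{ELL}, and in fact $\pi_1(M)$ is finite
\cite{Li,Wylie}. Two questions remain. Does the condition restrict which finite
groups occur? And what can be said if $W_t$ is allowed to grow slowly?

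\bigskip

\noindent{\bf B.} The model is the case $A=0$. Suppose that
$\Ric\ge-\varepsilon(n)/\diam(M)^2$. Gromov and Gallot showed that
$b_1(M)\le n$, and Gromov conjectured that $\pi_1(M)$ is virtually nilpotent,
see \cite{Gromov}. Using the theory of Cheeger and Colding \cite{CC}, Kapovitch
and Wilking \cite{KW} proved this with a bound for the index depending only on
$n$. Breuillard, Green and Tao \cite{BGT} gave another proof of virtual
nilpotency, without the bound for the index.

Fundamental groups in the presence of a drift are studied in \cite{WW},
\cite{Jaramillo} and \cite{GKW}, and the theorem of Kapovitch and Wilking is
extended to RCD$(K,N)$ spaces in \cite{DSZZ}. The uniform estimates in these
papers depend on bounds for $f$ or $A$, or on a finite synthetic dimension $N$.
A lower bound for $\Ric_A$ alone corresponds to $N=\infty$, where there is no
volume doubling. Nor can the drift be removed in general by a change of metric,
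as the examples of W.-Q. Li on homotopy spheres show \cite{WQLi}; see also
\cite{RT}. Nevertheless no bound on the drift is needed:

\begin{theorem}\label{th:main}
For each $n$ there are $\varepsilon(n)>0$ and $C(n)<\infty$ with the following
property. Let $M$ be a compact connected Riemannian $n$-manifold, and suppose
that for some smooth vector field $A$
$$\Ric_A\ge-\varepsilon(n)/\diam(M)^2 .$$
Then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$, class at most
$C(n)$ and torsion-free rank at most $n$. In particular $b_1(M)\le n$. Moreover
every subgroup of $\pi_1(M)$ is generated by $C(n)$ elements.
\end{theorem}

By a {\it symmetry} we mean an isometry which preserves $A$. Most of the proof
concerns finite groups of symmetries, and it also gives:

\begin{theorem}\label{th:finite}
Let $M$ be a compact connected $n$-manifold with $\Ric_A\ge0$. Every finite
group of symmetries of $M$ is generated by $C(n)$ elements and has a nilpotent
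subgroup of index and class at most $C(n)$. Here $C(n)$ can be computed from
$n$.
\end{theorem}

The proof in \cite{KW} is by contradiction and compactness, so even for $A=0$
it does not give computable constants. Tori show that the bound $n$ for the
rank is sharp. Examples of Bru\`e, Naber and Semola \cite{BNS} show that
`nilpotent' cannot be replaced by `abelian', even when $A=0$ and $\Ric>0$.

Every finite group is the fundamental group of a compact $n$-manifold if
$n\ge4$. A non-abelian simple group with a proper subgroup of index at most $C$
has order at most $C!$. So we obtain what is, to our knowledge, the first
topological obstruction to $\Ric_A>0$ other than an infinite fundamental group:

\begin{corollary}
In each dimension only finitely many non-abelian finite simple groups are
fundamental groups of compact manifolds with $\Ric_A\ge0$. For each $n\ge4$
there are compact $n$-manifolds with finite fundamental group on which no
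metric and vector field satisfy $\Ric_A\ge0$.
\end{corollary}

\noindent{\bf C.} In \S2 we replace volume comparison by an entropy estimate,
in which $n$ enters only as the number of directions at the starting point.
The main new step is in \S3. There $W_t$ is filtered once more, by conditioning
on the end point of the path modulo a finite group $G$. The squared norm of the
result is essentially monotone and at most $n$, and its decrease controls how
the geometry of the $G$-orbits varies over $M$. This takes over the role played
in \cite{KW} by gradient flows of harmonic functions. Finite groups are treated
in \S4. In \S5 we deduce Theorem \ref{th:main}, using the structure theorem for
approximate groups \cite{BGT}. Two algebraic lemmas are proved in the Appendix.

We write $\nu_{x,t}$ for the law of $x_t$ when $x_0=x$, and $p_t(x,\cdot)$ for
its density with respect to Riemannian volume. For probability measures,
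$\|\nu-\nu'\|=\sup_E|\nu(E)-\nu'(E)|$. Also
$\Ent_\nu f=\int f\log f\,d\nu-\int f\,d\nu\,\log\int f\,d\nu$.

\bigskip

\noindent{\bf Remark:} Kapovitch and Wilking also prove a local Margulis lemma,
and they bound the class by $n$. Neither is obtained here for general $A$.

\section{Heat kernels and entropy}

{\bf A.} In \S\S2--4 we assume that $\Ric_A\ge-1$. In this section $M$ may be
any connected covering of a compact manifold, with the lifted metric and drift.
For bounded Lipschitz $\psi$ and $t>0$,
\begin{equation}\label{dP}
dP_t\psi(v)=\E\,d\psi(W_tv),\qquad |W_tv|^2\le e^t|v|^2 .
\end{equation}
It\^o's formula for the martingale $P_{t-s}\psi(x_s)$ gives, for bounded $\psi$
(non-negative in the second identity),
\begin{equation}\label{ito}
\begin{aligned}
\Var_{\nu_{x,t}}\psi&=\int_0^tP_s|\nabla P_{t-s}\psi|^2(x)\,ds,\\
\Ent_{\nu_{x,t}}\psi&=\frac12\int_0^tP_s
\Big(\frac{|\nabla P_{t-s}\psi|^2}{P_{t-s}\psi}\Big)(x)\,ds .
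\end{aligned}
\end{equation}
From (\ref{dP}) and (\ref{ito}) come the well known inequalities \cite{BGL}
\begin{equation}\label{poin}
(1-e^{-t})|\nabla P_t\psi|^2(x)\le\Var_{\nu_{x,t}}\psi
\le(e^t-1)P_t|\nabla\psi|^2(x).
\end{equation}

Set
$$\delta_t(x,y)=e^{-t/2}\sup\{P_t\psi(x)-P_t\psi(y):
\psi\hbox{ bounded and 1-Lipschitz}\}.$$
These are pseudo-metrics, invariant under symmetries, with $\delta_0=d$. They
are non-increasing in $t$ by (\ref{dP}).

\begin{lemma}\label{le:delta}
For $0\le t\le1$ and $0<s\le1$,
\begin{eqnarray}
\|\nu_{x,t+s}-\nu_{y,t+s}\|&\le&2\delta_t(x,y)/\sqrt s,\label{tv}\\
\int\sqrt{p_s(x,z)p_s(y,z)}\,dz&\le&\exp\big(-\delta_s(x,y)^2/16s\big).
\label{aff}
\end{eqnarray}
\end{lemma}

\pf By (\ref{poin}), $P_s1_E$ is $s^{-1/2}$-Lipschitz for each Borel set $E$.
This gives (\ref{tv}). If $\psi$ is 1-Lipschitz, the martingale
$P_{s-r}\psi(x_r)$ has quadratic variation at most $e^s-1\le2s$. So
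$P_se^{\lambda\psi}\le\exp(\lambda P_s\psi+\lambda^2s)$ for real $\lambda$. By
Cauchy--Schwarz the left side of (\ref{aff}) is at most
$$\big(P_se^{-\lambda\psi}(x)\,P_se^{\lambda\psi}(y)\big)^{1/2}
\le\exp\big(-\tfrac\lambda2(P_s\psi(x)-P_s\psi(y))+\lambda^2s\big).$$
Take $\lambda=\delta_s(x,y)/4s$ and optimize over $\psi$. \epf

\noindent{\bf B.} Part (i) of the next lemma is obtained by summing the first
inequality in (\ref{poin}) over a basis. Bamler \cite{Bamler} uses estimates of
this kind for super Ricci flows.

\begin{lemma}\label{le:pack}
Fix $x\in M$ and $0<\sigma\le t\le1$, and let
$$H(y)=\int p_\sigma(y,z)\log\frac{p_\sigma(y,z)}{p_{t+\sigma}(x,z)}\,dz\ \ge0.$$
\begin{enumerate}
\item[(i)] $\int H\,d\nu_{x,t}\le\frac n2\log(6t/\sigma)$.
\item[(ii)] Let $E$ be a finite set of symmetries with $H(gy)\le h$ for all
$g\in E$. Then at least $\half e^{-h}|E|$ elements $g$ of $E^{-1}E$ satisfy
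$$\delta_\sigma(y,gy)^2\le16\sigma(h+1).$$
\end{enumerate}
\end{lemma}

\pf (i) Let $\{E_k\}$ be a finite partition of $M$ into sets of positive volume
and put $f_k^s=P_s1_{E_k}$. For a unit vector $v\in T_yM$ apply (\ref{poin}) at
$y$ to $\psi=\sum_k(df^s_k(v)/f^s_k(y))1_{E_k}$. This gives
$\sum_kdf^s_k(v)^2/f^s_k(y)\le(1-e^{-s})^{-1}\le1+1/s$. Hence
$$\sum_k|\nabla f^s_k|^2/f^s_k\le n(1+1/s),$$
and by (\ref{ito})
$$\int\sum_kf^\sigma_k(y)\log\frac{f^\sigma_k(y)}{f^{t+\sigma}_k(x)}\,
\nu_{x,t}(dy)\le\frac n2\int_\sigma^{t+\sigma}\Big(1+\frac1s\Big)ds
\le\frac n2\log\frac{6t}\sigma .$$
Along a refining sequence of partitions which generates the Borel sets, the
integrand on the left increases to $H(y)$.

(ii) The unit vectors $\zeta_g=\sqrt{p_\sigma(gy,\cdot)}$ of $L^2(M)$ have
inner product at least $e^{-h/2}$ with $\sqrt{p_{t+\sigma}(x,\cdot)}$, by
Jensen's inequality. So their mean over $g\in E$ has squared norm at least
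$e^{-h}$. Therefore, for some $g_0\in E$, the mean of
$\langle\zeta_{g_0},\zeta_g\rangle$ is at least $e^{-h}$. Each term is at most
1. By (\ref{aff}) it is at most $e^{-h-1}$ unless
$\delta_\sigma(y,g_0^{-1}gy)^2\le16\sigma(h+1)$. \epf

\section{The filtered derivative flow}

{\bf A.} Now let $M$ be compact and let $G$ be a finite group of symmetries.
Let $\V$ be the space of square integrable $G$-invariant vector fields. For
$v\in T_xM$ and $t>0$ let $\bar W_tv$ be the orthogonal projection, in mean
square, of $W_tv$ on the closed subspace $\{Y(x_t):Y\in\V\}$. If $G$ acts
freely this is the conditional expectation of the derivative flow on $M/G$
given the position at time $t$. Set
$$Q_t(v)=\E|W_tv-\bar W_tv|^2=\min_{Y\in\V}\E|W_tv-Y(x_t)|^2,$$
$$\theta_t(x)=e^{-t}\sum_{i=1}^n\E|\bar W_te_i|^2\in[0,n],$$
where $e_1,\dots,e_n$ is an orthonormal basis of $T_xM$.

\begin{lemma}\label{le:mono}
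For $t,\sigma>0$,
$$\sum_i\E\,Q_\sigma(\bar W_te_i)\le
e^{t+\sigma}\big(\theta_t(x)-\theta_{t+\sigma}(x)\big).$$
\end{lemma}

\pf Write $W_{t+\sigma}=W'W_t$, with $W'$ the solution operator of (\ref{W})
over $[t,t+\sigma]$. If $Y\in\V$ then so is
$Y'(y)=\E_y[W_\sigma^*Y(x_\sigma)]$. By the Markov property
$$\E\langle W'(W_tv-\bar W_tv),Y(x_{t+\sigma})\rangle
=\E\langle W_tv-\bar W_tv,Y'(x_t)\rangle=0 .$$
So $\bar W_{t+\sigma}v$ is also the projection of $W'\bar W_tv$, and
$$\E|W'\bar W_tv-\bar W_{t+\sigma}v|^2\le
e^\sigma\E|\bar W_tv|^2-\E|\bar W_{t+\sigma}v|^2 .$$
Now $\bar W_{t+\sigma}v=Y(x_{t+\sigma})$ for a fixed $Y\in\V$. Conditioning on
the path up to time $t$ shows that the left side is at least
$\E\,Q_\sigma(\bar W_tv)$. \epf

The lemma gives Poincar\'e and logarithmic Sobolev inequalities in which the
Riemannian metric is replaced by $Q_\sigma/\sigma$. Their constants do not
depend on $\sigma$, however small it is.

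\begin{theorem}\label{th:key}
Let $\omega$ be a probability measure on $(0,1]$ and put
$Q=\int\sigma^{-1}Q_\sigma\,\omega(d\sigma)$. For each $x\in M$ there is
$t\in[\half,1]$ such that $\nu=\nu_{x,t}$ has the following property. If
$b_1,\dots,b_k$ are $G$-invariant Lipschitz functions and, for almost all $y$,
$$\sum_jdb_j(v)^2\le L\,Q(v),\qquad v\in T_yM,$$
then
$$\sum_j\Var_\nu b_j\le15nL,\qquad\sum_j\Ent_\nu(b_j^2)\le30nL .$$
\end{theorem}

\pf For $G$-invariant $\psi$ we have $\nabla\psi\in\V$, so (\ref{dP}) becomes
$dP_r\psi(v)=\E\,d\psi(\bar W_rv)$. Put $R_r=\sum_i\E\,Q(\bar W_re_i)$, a
function of the starting point. By Cauchy--Schwarz
$$\sum_j|\nabla P_rb_j|^2\le LR_r,\qquad
\sum_j\frac{|\nabla P_r(b_j^2)|^2}{P_r(b_j^2)}\le4LR_r ,$$
where functions which vanish identically are omitted. By (\ref{ito}) the two
sums in the statement are at most $L\Lambda(t)$ and $2L\Lambda(t)$, for
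$\Lambda(t)=\int_0^tP_sR_{t-s}(x)\,ds$. Lemma \ref{le:mono} gives, at every
point,
$$\int_0^1R_r\,dr\le e^2\int\frac{\omega(d\sigma)}\sigma
\int_0^1(\theta_r-\theta_{r+\sigma})\,dr
\le e^2\int\frac{\omega(d\sigma)}\sigma\int_0^\sigma\theta_r\,dr\le e^2n .$$
Hence $\int_0^1\Lambda(t)\,dt\le e^2n$, and $\Lambda(t)\le2e^2n<15n$ for some
$t\in[\half,1]$. \epf

\noindent{\bf B.} We apply this to functions which measure how well the
diffusion has spread along the $G$-orbits. Let
$$p^G_t(y,z)=\frac1{|G|}\sum_{g\in G}p_t(y,gz),\qquad q_t=p_t/p_t^G .$$
Thus $p_t^G(y,\cdot)$ is the density of $\nu^G_{y,t}$, the mean of the measures
$\nu_{gy,t}$. For fixed $y$ we regard $q_t$ as a function of $z$, and write
$\|\cdot\|_1$ for the norm of $L^1(\nu^G_{y,t})$. Set
$$\varphi(r)=\frac{(1-r)^2}{2(1+r)},\qquad\hbox{so that}\quad
0<\varphi''(r)=\frac4{(1+r)^3}\le\frac1r .$$
For equivalent probability measures, Cauchy--Schwarz and the bound
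$\varphi(r)\le\half|1-r|$ give
\begin{equation}\label{lecam}
\|\nu-\nu'\|^2\le\int\varphi(d\nu/d\nu')\,d\nu'\le\|\nu-\nu'\|.
\end{equation}

Let $\hat G$ be the set of classes of irreducible unitary representations of
$G$. For $\pi\in\hat G$, of dimension $d_\pi$, let $\Pi_\pi$ be the projection
of functions on $M$ onto their $\pi$-isotypic part. For $\Sigma\subset\hat G$
put $\Pi_\Sigma=\sum_{\pi\in\Sigma}\Pi_\pi$ and
$\dim\Sigma=\sum_{\pi\in\Sigma}d_\pi$. Define
$$u^G_t(y)=\int\varphi(q_t)\,d\nu^G_{y,t},\qquad
a^\pi_t(y)=\int|\Pi_\pi q_t|^2\,d\nu^G_{y,t}.$$
Both are smooth and $G$-invariant in $y$, and $0\le u_t^G\le1$.

With respect to normalized counting measure on $G$, the operator $\Pi_\pi$ is
convolution with a function of supremum norm $d_\pi^2$ and $L^2$ norm $d_\pi$.
Since $q_t\ge0$ has mean 1 on each orbit, $|\Pi_\pi q_t|\le d_\pi^2$. If
$\Pi_\pi f=0$ then $a_t^\pi=\int\overline{\Pi_\pi q_t}\,(q_t-f)\,d\nu^G_{y,t}$.
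So
\begin{equation}\label{abound}
a_t^\pi(y)\le d_\pi^2\|q_t-f\|_1\qquad\hbox{whenever }\Pi_\pi f=0,
\end{equation}
and in particular $a_t^\pi\le d_\pi^2$.

If $f_1$ and $f_2>0$ solve the forward equation and $\Phi$ is smooth,
integration by parts gives
\begin{equation}\label{forward}
\frac d{dt}\int\Phi(f_1/f_2)f_2\,dz
=-\frac12\int\Phi''(f_1/f_2)\,|\nabla(f_1/f_2)|^2f_2\,dz .
\end{equation}
Now $p_t$, $p_t^G$ and the real and imaginary parts of $\Pi_\pi p_t$ are
solutions. Therefore
\begin{equation}\label{decay}
\begin{aligned}
-\partial_tu^G_t&=\frac12\int\varphi''(q_t)|\nabla q_t|^2\,d\nu^G_{y,t},\\
-\partial_ta^\pi_t&=\int|\nabla\Pi_\pi q_t|^2\,d\nu^G_{y,t},
\end{aligned}
\end{equation}
and both functions are non-increasing in $t$.

\begin{proposition}\label{pr:deform}
For $v\in T_yM$ and $t>0$,
$$du_t^G(v)^2\le-2\,\partial_tu^G_t(y)\,Q_t(v),\qquad
da_t^\pi(v)^2\le-4d_\pi^2\,\partial_ta_t^\pi(y)\,Q_t(v).$$
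\end{proposition}

\pf Each of the two functions has the form
$$f(y)=\int\Psi\big((p_t(y,gz))_{g\in G}\big)\,dz,$$
with $\Psi$ smooth on $(0,\infty)^G$ and homogeneous of degree one. Fix $y$.
Let $\Psi_g(z)$ be the $g$-th partial derivative of $\Psi$, evaluated at the
argument shown, and put $\psi(z)=\sum_g\Psi_g(g^{-1}z)$. Thus $\psi$ is the
derivative of the integral with respect to the function $p_t(y,\cdot)$, and
$$df(v)=dP_t\psi(v)=\E\,d\psi(W_tv).$$
Differentiating Euler's identity in $z$ gives
$\sum_gp_t(y,gz)\,d\Psi_g(z)=0$. So for $Y\in\V$
$$\E\,d\psi(Y(x_t))=\int\sum_gp_t(y,gz)\,d\Psi_g(Y(z))\,dz=0 .$$
Consequently $df(v)=\E\,d\psi(W_tv-\bar W_tv)$. In this formula we may replace
$\psi$ by any $\psi_0$ for which $\psi-\psi_0$ is $G$-invariant, by the
definition of $\bar W_t$. Thus
$$df(v)^2\le P_t|\nabla\psi_0|^2(y)\,Q_t(v).$$

The variation of $p_t^G$ contributes only a $G$-invariant function to $\psi$.
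For $u_t^G$ we may therefore take $\psi_0=\varphi'(q_t)$. By (\ref{decay}),
$$P_t|\nabla\psi_0|^2(y)=\int q_t\,\varphi''(q_t)^2|\nabla q_t|^2\,d\nu_{y,t}^G
\le-2\,\partial_tu_t^G(y).$$
For $a_t^\pi$ we may take $\psi_0=2\,{\rm Re}\,\Pi_\pi q_t$. As $\Pi_\pi$ is
idempotent, Cauchy--Schwarz on $G$ bounds $|\nabla\Pi_\pi q_t|^2$ by $d_\pi^2$
times its mean over the $G$-orbit. That mean has the same integral for
$\nu_{y,t}$ as for $\nu_{y,t}^G$. So
$P_t|\nabla\psi_0|^2(y)\le-4d_\pi^2\,\partial_ta_t^\pi(y)$. \epf

Take $\omega(d\sigma)=d\sigma/(\ell\sigma)$ on an interval
$[\tau,e^\ell\tau]\subset(0,1]$. Put $\bar u=\int u^G_\sigma\,\omega(d\sigma)$
and $\bar a^\pi=\int a^\pi_\sigma\,\omega(d\sigma)$. The total decrease in time
of $u^G$ is at most 1, and that of $a^\pi$ is at most $d_\pi^2$. So the
proposition and Cauchy--Schwarz give
\begin{equation}\label{averaged}
d\bar u(v)^2\le\frac2\ell\,Q(v),\qquad
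d\bar a^\pi(v)^2\le\frac{4d_\pi^4}\ell\,Q(v).
\end{equation}

\bigskip

\noindent{\bf C.} We also need the gradient part of $\bar W_t$. For
$v\in T_yM$ set
$$w_t(v)=e^{-t}\sup_\psi\frac{dP_t\psi(v)^2}{P_t|\nabla\psi|^2(y)},\qquad
J_t(v)=\sup_\psi\frac{dP_t\psi(v)^2}{\Var_{\nu_{y,t}}\psi}
=\int\frac{\big(d_yp^G_t(v)\big)^2}{p^G_t}\,dz .$$
The suprema are over non-constant smooth $G$-invariant $\psi$. Then $e^tw_t(v)$
is the squared norm of the projection of $W_tv$ on the closure of
$\{\nabla\psi(x_t)\}$. It is the metric which Gigli and Mantegazza \cite{GM}
associate to a heat flow, here on $M/G$. In particular $w_t$ is a quadratic
form and $w_t(v)\le|v|^2$. It is non-increasing in $t$, because
$|\nabla P_s\psi|^2\le e^sP_s|\nabla\psi|^2$.

Let $\mu$ be the invariant probability measure of the diffusion, and put
$$w^G(t)=\int{\rm trace}\,w_t\,d\mu\in[0,n],\qquad
J^G(t)=\int{\rm trace}\,J_t\,d\mu .$$

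\begin{lemma}\label{le:fisher}
For $0<s<t$,
$$\frac{w^G(t)}t\le J^G(t)\le\frac{e^t\,w^G(s)}{t-s}.$$
\end{lemma}

\pf The first inequality follows from (\ref{poin}), since $e^t-1\le te^t$. For
the second, if $s\le r\le t$ then
$$dP_t\psi(v)^2\le e^rw_r(v)\,P_r|\nabla P_{t-r}\psi|^2
\le e^tw_s(v)\,P_r|\nabla P_{t-r}\psi|^2 .$$
Integrate over $r\in[s,t]$ and use (\ref{ito}). \epf

\section{Finite groups of symmetries}

{\bf A.} Let $\Gamma$ be a finite group of symmetries of the compact manifold
$M$, and let $\rho=\diam(M/\Gamma)$. Fix $x\in M$. As is standard,
$$S=\{\gamma\in\Gamma:d(x,\gamma x)\le3\rho\}$$
generates $\Gamma$. For $t\in[\half,1]$, (\ref{tv}) gives
$\|\nu_{x,t}-\nu_{y,t}\|\le3d(x,y)$. Every $y$ has a translate within $\rho$ of
$x$, and $\mu=\int\nu_{y,t}\,\mu(dy)$. Hence
\begin{equation}\label{numu}
|\nu_{x,t}(E)-\mu(E)|\le3\rho\qquad\hbox{for $\Gamma$-invariant }E\subset M.
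\end{equation}

Let $G$ be a normal subgroup of $\Gamma$. Then $\Gamma$ acts on $\hat G$ by
conjugation, $u_t^G$ is $\Gamma$-invariant, and
$a_t^{\gamma\pi}(\gamma y)=a_t^\pi(y)$. Put
$$U^G(t)=\int u_t^G\,d\mu .$$
In the next three lemmas {\it we assume that $U^G(\tau)\le1/100$, and that
$\rho$ and $\tau$ are smaller than a positive number which depends only on $n$
and on the parameters $\eta,\lambda\in(0,1)$ in the statement.}

\begin{lemma}\label{le:steep}
There is $K=K(n,\eta)>1$ such that $U^G(K\tau)\le\eta$.
\end{lemma}

\pf Form $\bar u$ on the interval $[\tau,\tau']$, where $\tau'=e^\ell\tau$.
Then $u^G_{\tau'}\le\bar u\le u_\tau^G$. By (\ref{averaged}), the measure $\nu$
of Theorem \ref{th:key} has $\Var_\nu\bar u\le30n/\ell$. Let
$$E_1=\{\bar u\le1/50\},\qquad E_2=\{\bar u>1/25\}.$$
We have $\mu(E_1)\ge1/2$, so $\nu(E_1)\ge1/4$ by (\ref{numu}). Since
$\Var_\nu\bar u\ge\nu(E_1)\nu(E_2)/2500$,
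$$\mu(E_2)\le3\cdot10^5\,n/\ell+3\rho .$$

Let $y\notin E_2$. By (\ref{lecam}), $\|\nu_{y,\tau'}-\nu^G_{y,\tau'}\|\le1/5$.
So $\|\nu_{y,\tau'}-\nu_{gy,\tau'}\|\le2/5$ for every $g\in G$. The integral in
(\ref{aff}) for these two measures is then at least $3/5$, whence
$\delta_{\tau'}(y,gy)\le3\sqrt{\tau'}$. By (\ref{tv}) and (\ref{lecam}),
$u^G_{\tau'+s}(y)\le6\sqrt{\tau'/s}$. Choose first $\ell$ and then $s/\tau'$
large. \epf

Next we go back to times much shorter than $\tau$. At most points, $q_t$ is
then made up essentially of boundedly many representations. The Fourier
truncation in the proof is a familiar one, cf. \cite{Gowers}.

\begin{lemma}\label{le:approx}
There are an integer $m=m(n,\eta,\lambda)\ge1$ and a set $\Omega\subset M$ with
$\mu(\Omega)\ge1-\eta$ having the following property. For each $y\in\Omega$
there are $\Sigma_y\subset\hat G$ with $\dim\Sigma_y\le m$, and a convex
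combination $T_y$ of translations by elements of $G$, such that
$$\|q_t-T_y\Pi_{\Sigma_y}q_t\|_1\le\eta\qquad\hbox{for all }t\ge\lambda\tau .$$
\end{lemma}

\pf It is enough to prove this with $5\eta$ in place of $\eta$. Take
$K=K(n,\eta^2)$ from Lemma \ref{le:steep}. By (\ref{lecam}) the function
$\alpha(x')=\|\nu_{x',K\tau}-\nu^G_{x',K\tau}\|$ has
$\int\alpha\,d\mu\le\eta$. Set
$$\sigma=\lambda'\tau,\qquad h=\frac n{2\eta}\log(6K/\lambda'),$$
where $\lambda'\le\lambda/2$ is so small that
$128\lambda'(h+1)\le\lambda\eta^2$. Put $\beta=\frac14e^{-h}$ and
$$E_y=\{g\in G:\|\nu_{y,\lambda\tau}-\nu_{gy,\lambda\tau}\|\le\eta\},\qquad
\Omega=\{y:|E_y|\ge\beta|G|\}.$$

Apply Lemma \ref{le:pack} at a point $x'$, with times $K\tau$ and $\sigma$. By
part (i), $\nu^G_{x',K\tau}\{H>h\}\le\eta+\alpha(x')$. So for $y$ outside a set
of $\nu_{x',K\tau}$-measure at most $2\eta+2\alpha(x')$, at least half of the
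$g\in G$ have $H(gy)\le h$. Such $y$ lie in $\Omega$, by part (ii), (\ref{tv})
and the choice of $\lambda'$. Integrating over $x'$ gives
$\mu(\Omega)\ge1-4\eta$.

Let $y\in\Omega$ and let $T$ be the mean of the translations by elements of
$E_y$. The total variation distance is non-increasing in time. So for
$t\ge\lambda\tau$ we have $\|q_t-Tq_t\|_1\le2\eta$ and
$\|q_t-T^2q_t\|_1\le4\eta$. By Plancherel's formula
$$\sum_\pi d_\pi\|\pi(T)\|_{HS}^2=|G|/|E_y|\le1/\beta .$$
Let $\Sigma_y$ consist of those $\pi$ for which $\pi(T)$ has operator norm at
least $\eta\sqrt\beta$. Then $\dim\Sigma_y\le(\eta\beta)^{-2}$. The operator
$T^2(1-\Pi_{\Sigma_y})$ is convolution with a function on $G$ whose squared
$L^2$ norm is
$$\sum_{\pi\notin\Sigma_y}d_\pi\|\pi(T)^2\|_{HS}^2\le\eta^2 .$$
Its norm on $L^1(\nu_{y,t}^G)$ is therefore at most $\eta$. Take $T_y=T^2$.
\epf

\noindent{\bf B.} So far $\Sigma_y$ may vary with $y$ on the scale $\sqrt\tau$,
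which can be arbitrarily small compared with $\rho$. The logarithmic Sobolev
inequality shows that a single set will serve at most points.

\begin{lemma}\label{le:step}
There is a $\Gamma$-invariant set $\Sigma\subset\hat G$, with $\dim\Sigma$
bounded in terms of $n,\eta,\lambda$, such that
$G'=\bigcap_{\pi\in\Sigma}\ker\pi$ satisfies $U^{G'}(\lambda\tau)\le\eta$.
\end{lemma}

\pf It is enough to obtain the bound $7\eta$. Apply Lemma \ref{le:approx} with
parameters $\eta,\lambda/3$, to get $m$, $\Omega_1$, $\Sigma_y$ and $T_y$. Put
$\beta=\eta^2/m$. Apply it again with parameters $\beta/m^2,\lambda/3$, to get
an integer $k$ and a set $\Omega_2$.

From now on $\pi$ ranges over the representations with $d_\pi\le m$. Form
$\bar a^\pi$ on the interval $[\lambda\tau/e,\lambda\tau]$, so that $\ell=1$.
Let $a_*(y)$ be the $(k+1)$-th largest of the numbers $\bar a^\pi(y)$, counted
with multiplicity, or $0$ if there are at most $k$ of them. By (\ref{abound}),
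$a_*\le\beta$ on $\Omega_2$. Define
$$b_\pi=\min\{1,\ (\bar a^\pi-a_*)^+/\beta\}.$$
These functions are Lipschitz and $G$-invariant, and
$b_{\gamma\pi}(\gamma y)=b_\pi(y)$. At each point at most $k$ of them are
non-zero. Almost everywhere, $db_\pi=0$ where $b_\pi=0$, and $da_*$ is zero or
one of the $d\bar a^\pi$. So by (\ref{averaged})
$$\sum_\pi db_\pi(v)^2\le L\,Q(v),\qquad L=16km^4\beta^{-2}.$$

Let $\nu=\nu_{x,t}$ be given by Theorem \ref{th:key} and put
$c_\pi=\int b_\pi^2\,d\nu\in[0,1]$. Then $\sum c_\pi\le k$ and
$$\sum_\pi c_\pi\log\frac1{c_\pi}
=\sum_\pi\Ent_\nu(b_\pi^2)+\int\sum_\pi b_\pi^2\log\frac1{b_\pi^2}\,d\nu
\le30nL+k .$$
Set $c=\exp(-(30nL+k)/\eta)$ and $\Sigma_0=\{\pi:c_\pi\ge c\}$. It follows that
\begin{equation}\label{tail}
\sum_{\pi\notin\Sigma_0}c_\pi\le\eta .
\end{equation}

Fix an integer $N>2k/c$. If $\rho$ is small enough, then for $\gamma\in S^N$
$$|c_{\gamma\pi}-c_\pi|\le\|\nu_{\gamma^{-1}x,t}-\nu_{x,t}\|\le9N\rho\le c/2 .$$
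So $S^N\Sigma_0$ has at most $2k/c$ elements. Two consecutive terms of the
increasing sequence $S^j\Sigma_0$, $0\le j\le N$, must then be equal. Hence
$\Sigma=S^N\Sigma_0$ is $\Gamma$-invariant, and $\dim\Sigma\le2km/c$.

The set $E$ of points where $b_\pi=1$ for some $\pi\notin\Sigma$ is
$\Gamma$-invariant. By (\ref{tail}) and (\ref{numu}), $\mu(E)\le2\eta$. Let
$y\in(\Omega_1\cap\Omega_2)\setminus E$, which excludes a set of measure at
most $4\eta$. For $\pi\in\Sigma_y\setminus\Sigma$ we have
$a^\pi_{\lambda\tau}(y)\le\bar a^\pi(y)<2\beta$. Therefore, writing
$q=q_{\lambda\tau}$,
$$\|q-T_y\Pi_{\Sigma_y\cap\Sigma}\,q\|_1\le\eta+\sqrt{2m\beta}\le3\eta .$$
The function $T_y\Pi_{\Sigma_y\cap\Sigma}\,q$ is $G'$-invariant. So $q$ is
within $6\eta$ of its mean over $G'$. This says that
$\|\nu_{y,\lambda\tau}-\nu^{G'}_{y,\lambda\tau}\|\le3\eta$, and (\ref{lecam})
completes the proof. \epf

\noindent{\bf C.} We now iterate Lemma \ref{le:step}. Each step raises the
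quantity $w$ of \S3C by a definite amount, so the number of steps is bounded.

\begin{theorem}\label{th:series}
There are $\varepsilon_1>0$ and $C_1$, computable from $n$, with the following
property. Suppose that $\rho\le\varepsilon_1$ and that $F$ is a normal subgroup
of $\Gamma$ with
$$\delta_{\varepsilon_1^2}(x,gx)\le\varepsilon_1\qquad\hbox{for all }g\in F.$$
Then there are normal subgroups $F=G_0\supset G_1\supset\dots\supset G_l=1$ of
$\Gamma$, with $l\le C_1$, such that $G_{j+1}$ is the common kernel of a
$\Gamma$-invariant set $\Sigma_j\subset\hat G_j$ with $\dim\Sigma_j\le C_1$.
\end{theorem}

\pf Since $F$ is normal, $\delta_{\varepsilon_1^2}(y,gy)\le3\varepsilon_1$ for
all $y\in M$ and $g\in F$. Let $G\subset F$ be a non-trivial normal subgroup of
$\Gamma$. By (\ref{tv}) and (\ref{lecam}), $U^G(10^6\varepsilon_1^2)\le1/100$.
Almost every $y$ has trivial stabilizer, and for such $y$ we have
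$\|\nu_{y,t}-\nu^G_{y,t}\|\to1-1/|G|$ as $t\to0$. So
$\liminf_{t\to0}U^G(t)\ge1/4$. There is therefore a first time
$$\tau_G\in(0,10^6\varepsilon_1^2]\qquad\hbox{with}\qquad U^G(\tau_G)=1/100 .$$

Take $\eta=10^{-10}$, let $K=K(n,\eta)$ be as in Lemma \ref{le:steep}, and put
$c=10^{-5}/\log K$. Choose $\lambda<1/K$, and then $\varepsilon_1$, so small
that Lemmas \ref{le:steep} and \ref{le:step} apply and
\begin{equation}\label{choice}
n\Big(\frac{\exp(10^6K\varepsilon_1^2)}{1-K\lambda}-1\Big)\le c .
\end{equation}
Write $\tau=\tau_G$ and let $G'$ be given by Lemma \ref{le:step}. It is normal
in $\Gamma$. We claim that
\begin{equation}\label{gain}
w^{G'}(K\lambda\tau)\ge w^G(K\tau)+c .
\end{equation}

To see this put $r_t=p_t^{G'}/p_t^G$ and
$$V(t)=\iint\varphi(r_t)\,d\nu^G_{y,t}\,\mu(dy),\qquad
I(t)=\iint r_t\log r_t\,d\nu^G_{y,t}\,\mu(dy).$$
By (\ref{lecam}) the $\mu$-mean of $\|\nu_{y,t}-\nu_{y,t}^G\|$ is at least
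$10^{-2}$ at $t=\tau$ and at most $10^{-5}$ at $t=K\tau$. The corresponding
mean for $G'$ is at most $10^{-5}$ at both times. Using (\ref{lecam}) again,
$$V(\tau)-V(K\tau)\ge(10^{-2}-10^{-5})^2-2\cdot10^{-5}\ge10^{-5}.$$
By (\ref{forward}) and $\varphi''(r)\le1/r$ we have $-I'\ge-V'$. So
$I(\tau)-I(K\tau)\ge10^{-5}$.

On the other hand
$$I(t)=\iint\big(p_t^{G'}\log p_t^{G'}-p_t^G\log p_t^G\big)\,dz\,\mu(dy).$$
Both kernels satisfy the backward equation in $y$, and $\mu$ is invariant.
Hence $-I'=\half(J^{G'}-J^G)$. For $\tau\le t\le K\tau$, Lemma \ref{le:fisher}
with $s=K\lambda\tau$, together with (\ref{choice}), gives
$$t\big(J^{G'}(t)-J^G(t)\big)\le w^{G'}(K\lambda\tau)-w^G(K\tau)+c .$$
Integrating against $dt/t$ shows that the right side is at least $2c$. This is
(\ref{gain}).

If $G'\ne1$ then $\tau_{G'}\le\lambda\tau_G$, and so
$w^{G'}(K\tau_{G'})\ge w^G(K\tau_G)+c$. These numbers lie in $[0,n]$. The
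sequence $G_0=F$, $G_{j+1}=G_j'$ therefore reaches the trivial group in at most
$n/c+1$ steps. All the constants have been chosen explicitly. \epf

\noindent{\it Proof of Theorem \ref{th:finite}.} Multiplying the metric by a
constant, and $A$ by its reciprocal, leaves the bilinear form $\Ric_A$
unchanged. So we can assume that $\diam(M)\le\varepsilon_1$. Apply Theorem
\ref{th:series} with $F=\Gamma$, and then Lemma A1 of the Appendix. \epf

\section{The fundamental group}

{\bf A.} Let $M$ be compact, with $\Ric_A\ge-1$ and diameter $\rho$. We now work
on the universal cover $\tilde M$, with $\Gamma=\pi_1(M)$ acting by deck
transformations. Fix $x\in\tilde M$ and $r\ge4\rho$, and put
$$\B=\{g\in\Gamma:\delta_{r^2}(x,gx)\le r\}.$$
This set is symmetric and contains the identity.

\begin{proposition}\label{pr:growth}
There is $C_2=C_2(n)$ such that, if $k$ is a positive integer with
$50nkr\le1$, then $\B$ is finite and
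$$|\B^k|\le C_2\,k^{n+1/2}\,|\B| .$$
\end{proposition}

\pf Put $\eta=1/(10n)$ and $t=(50nkr)^2$. For $g\in\B^k$ we have
$\delta_{r^2}(x,gx)\le kr$. So by (\ref{tv})
\begin{equation}\label{near}
\|\nu_{x,t}-\nu_{gx,t}\|\le\eta/2 .
\end{equation}
In particular $g$ cannot move a compact set of $\nu_{x,t}$-measure greater than
$3/4$ off itself. Thus $\B^k$ is finite.

Apply Lemma \ref{le:pack} with
$$\sigma=ar^2k^{-1/(4n)},\qquad h=\frac n{2(1-\eta)}\log\frac{6t}\sigma .$$
Here $a=a(n)\le1$ is so small that $16\sigma(h+1)\le r^2/4$ for all $k\ge1$.
Since $(n+\frac18)/(1-\eta)\le n+\half$, we have $e^h\le C(n)k^{n+1/2}$.

By part (i) of the lemma $\nu_{x,t}\{H\le h\}\ge\eta$. By (\ref{near}),
$\nu_{x,t}\{y:H(gy)\le h\}\ge\eta/2$ for each $g\in\B^k$. So there is a point
$y$ with $H(gy)\le h$ for at least $\eta|\B^k|/2$ of these $g$. By part (ii),
at least $\frac14\eta e^{-h}|\B^k|$ elements $g\in\Gamma$ satisfy
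$$\delta_{r^2}(y,gy)\le\delta_\sigma(y,gy)\le r/2 .$$
Choose $\gamma\in\Gamma$ with $d(y,\gamma x)\le\rho\le r/4$. Then
$\gamma^{-1}g\gamma\in\B$ for each of them. \epf

\noindent{\bf B.} A {\it $K$-approximate group} is a finite symmetric subset
$E$ of a group, containing the identity, such that $E^2\subset E'E$ for some
symmetric set $E'\subset E^3$ with $|E'|\le K$. We use the following result of
Breuillard, Green and Tao \cite[Theorem 1.6]{BGT}.

\medskip

{\it If $E$ is a $K$-approximate group in $\Gamma$, there are a subgroup
$\Gamma_1$ and a finite normal subgroup $F$ of $\Gamma_1$ with the following
properties, where $C_3$ depends only on $K$. The set $E$ is covered by $C_3$
left cosets of $\Gamma_1$. The group $\Gamma_1/F$ is nilpotent, with class and
number of generators at most $C_3$. The set $E^4$ contains $F$ and a generating
set of $\Gamma_1$.}

\bigskip

\noindent{\it Proof of Theorem \ref{th:main}.} After rescaling we have
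$\Ric_A\ge-1$ and $\rho=\sqrt{\varepsilon(n)}$. We shall take $r$ small in
terms of $n$, and then $\rho$ small in terms of $r$ and $n$. None of the
constants $C_i$ depends on these choices.

By Proposition \ref{pr:growth}, $|\B^5|\le K|\B|$ with $K=K(n)$. Take a maximal
set $E'\subset\B^4$ for which the translates $g\B$, $g\in E'$, are disjoint.
Then $|E'|\le K$ and $\B^4\subset E'\B^2$. So $E=\B^2$ is a $2K$-approximate
group, and we obtain $\Gamma_1$, $F\subset\B^8$ and an integer $C_3=C_3(n)$.

The set $S=\{\gamma:d(x,\gamma x)\le3\rho\}$ generates $\Gamma$, and
$S^{C_3}\subset\B$ if $3C_3\rho\le r$. The number of left cosets of $\Gamma_1$
met by $S^j$ increases strictly with $j$ until all are met. Hence
$[\Gamma:\Gamma_1]\le C_3$.

Let $d$ be the torsion-free rank of $\Gamma_1/F$, which is bounded in terms of
$C_3$. The set $\B_1=\B^8\cap\Gamma_1$ generates $\Gamma_1$, and
$|\B_1|\ge|\B|/C_3$. By Lemma A2 and Proposition \ref{pr:growth} there is
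$C_4=C_4(n)$ with
$$k^d\,|\B|/C_3\le|\B^{C_4k}|\le C_2(C_4k)^{n+1/2}|\B|
\qquad\hbox{whenever }50nC_4kr\le1 .$$
If $d\ge n+1$ this fails for some $k$ depending only on $n$. So $d\le n$ when
$r$ is small enough.

It remains to deal with $F$. The group $\Gamma_1$ is virtually polycyclic and
hence residually finite. Choose a normal subgroup $\Gamma_2$ of finite index in
$\Gamma_1$ with $\Gamma_2\cap F=1$. The finite group $\Gamma_1/\Gamma_2$ acts
by symmetries on the compact manifold $\tilde M/\Gamma_2$, and it contains $F$
as a normal subgroup. The quotient $\tilde M/\Gamma_1$ is connected and is
covered by $C_3$ balls of radius $\rho$, so its diameter is at most $2C_3\rho$.
For $g\in F$ we have $\delta_{r^2}(x,gx)\le8r$ on $\tilde M$, and passing to a
quotient does not increase $\delta_t$. Theorem \ref{th:series} therefore
applies once $8r$ and $2C_3\rho$ are at most $\varepsilon_1$.

Let $\Gamma_0\subset\Gamma_1$ be the preimage of the subgroup given by Lemma
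A1. Its index is bounded in terms of $n$. Regarding the $G_j$ as subgroups of
$F$, we have $[\Gamma_0,\Gamma_0\cap G_j]\subset G_{j+1}$, because
$\Gamma_2\cap F=1$. So $\Gamma_0$ is nilpotent of class at most $C_3+C_1$. Its
torsion-free rank is $d\le n$, and $b_1(M)\le b_1(\Gamma_0)\le d$.

Finally, both $\Gamma_0\cap F$ and $\Gamma_0/(\Gamma_0\cap F)$ have subnormal
series with boundedly many cyclic factors. The same is then true of every
subgroup of $\Gamma_0$. This bounds the number of generators of every subgroup
of $\Gamma$. \epf

\section*{Appendix \hskip 8pt Two algebraic lemmas}

{\bf Lemma A1} {\it Let $\Gamma$ be a finite group with a series
$F=G_0\supset\dots\supset G_l=1$ as in the conclusion of Theorem
\ref{th:series}. There is a subgroup $\Gamma_0$, with index bounded by a
computable function of $C_1$, such that
$[\Gamma_0,\Gamma_0\cap G_j]\subset G_{j+1}$ for each $j$. The group
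$\Gamma_0\cap F$ has a subnormal series with at most $C_1^2$ cyclic factors.}

\medskip

\pf Let $\pi\in\Sigma_j$. Its stabilizer $\Gamma_\pi$ contains $G_j$ and has
index at most $C_1$. For $\gamma\in\Gamma_\pi$ there is $T_\gamma\in SU(d_\pi)$
with
$$\pi(\gamma g\gamma^{-1})=T_\gamma\pi(g)T_\gamma^{-1},\qquad g\in G_j .$$
By Schur's lemma $T_\gamma$ is unique up to a scalar. So these matrices form a
finite group, and $\gamma\mapsto T_\gamma$ is a homomorphism modulo scalars. By
Jordan's theorem this group has an abelian subgroup, containing its scalars,
whose index is bounded explicitly in terms of $d_\pi$. Let
$\Gamma'_\pi\subset\Gamma_\pi$ be its preimage.

For $g\in G_j$ the matrix $T_g$ is a multiple of $\pi(g)$. Hence
$[\Gamma'_\pi,\Gamma'_\pi\cap G_j]\subset\ker\pi$. Let $\Gamma_0$ be the
intersection of the $\Gamma'_\pi$ over all $j$ and $\pi\in\Sigma_j$. Then
$(\Gamma_0\cap G_j)/(\Gamma_0\cap G_{j+1})$ is a finite abelian subgroup of
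$U(\dim\Sigma_j)$, so it is generated by $C_1$ elements. \epf

\noindent{\bf Lemma A2} {\it Let $F$ be a finite normal subgroup of $\Gamma_1$,
with $\Gamma_1/F$ nilpotent of class at most $c$ and torsion-free rank
$d\ge1$. If $E$ is a finite symmetric generating set of $\Gamma_1$ containing
the identity, then $|E^{2\cdot4^cdk}|\ge k^d|E|$ for all $k\ge1$.}

\medskip

\pf Let $Z_i$ consist of the elements of $\Gamma_1$ which have a positive power
whose image lies in the $i$-th term of the lower central series of
$\Gamma_1/F$. These are normal subgroups. The quotients $Z_i/Z_{i+1}$,
$1\le i\le c$, are free abelian, with ranks $d_i$ adding up to $d$. The $i$-th
is spanned over the rationals by $i$-fold commutators of elements of $E$, and
hence by $E_i=E^{4^c}\cap Z_i$.

Choose $v_{i1},\dots,v_{id_i}\in E_i$ whose images have determinant of largest
absolute value. By Cramer's rule the image of every element of $E_i$ has
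coordinates in $[-1,1]$ with respect to them. Consider the $k^d$ products
$$g=\prod_{i=1}^c\prod_{j=1}^{d_i}v_{ij}^{2k_{ij}},\qquad0\le k_{ij}<k .$$
Let $g,g'$ be two of them, whose exponents first differ at level $i$. Then
$g^{-1}g'\in Z_i$ has a coordinate of absolute value at least 2, so it is not
in $E^2$. The sets $gE$ are therefore disjoint, and they all lie in
$E^{2\cdot4^cdk}$. \epf

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, {\it Analysis and Geometry of
Markov Diffusion Operators}, Springer, 2014.

\bibitem{Bamler} R. Bamler, Entropy and heat kernel bounds on a Ricci flow
background, arXiv:2008.07093.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, The structure of approximate
groups, {\it Publ. Math. IH\'ES} 116 (2012), 115--221.

\bibitem{BNS} E. Bru\`e, A. Naber and D. Semola, Compact manifolds with
unbounded nilpotent fundamental groups and positive Ricci curvature, preprint,
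2024.

\bibitem{CC} J. Cheeger and T. Colding, Lower bounds on Ricci curvature and the
almost rigidity of warped products, {\it Ann. of Math.} 144 (1996), 189--237.

\bibitem{DSZZ} Q. Deng, J. Santos-Rodr\'\i guez, S. Zamora and X. Zhao,
Margulis lemma on RCD$(K,N)$ spaces, preprint, 2023.

\bibitem{ELL} K. D. Elworthy, Y. Le Jan and X.-M. Li, Concerning the geometry
of stochastic differential equations and stochastic flows, arXiv:1911.07941.

\bibitem{EY} K. D. Elworthy and M. Yor, Conditional expectations for
derivatives of certain stochastic flows, {\it S\'eminaire de Probabilit\'es
XXVII}, Lecture Notes in Math. 1557, Springer, 1993.

\bibitem{GKW} G. Galloway, M. Khuri and E. Woolgar, A Bakry--\'Emery almost
splitting result with applications to the topology of black holes,
arXiv:2006.11482.

\bibitem{GM} N. Gigli and C. Mantegazza, A flow tangent to the Ricci flow via
heat kernels and mass transport, {\it Adv. Math.} 250 (2014), 74--104.

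\bibitem{Gowers} W. T. Gowers, Quasirandom groups, {\it Combin. Probab.
Comput.} 17 (2008), 363--387.

\bibitem{Gromov} M. Gromov, {\it Metric Structures for Riemannian and
Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{Jaramillo} M. Jaramillo, Fundamental groups of spaces with
Bakry--Emery Ricci tensor bounded below, arXiv:1309.6685.

\bibitem{KW} V. Kapovitch and B. Wilking, Structure of fundamental groups of
manifolds with Ricci curvature bounded below, arXiv:1105.5955.

\bibitem{WQLi} W.-Q. Li, Positive Bakry--\'Emery Ricci curvature on homotopy
spheres, arXiv:2608.24394.

\bibitem{Li} X.-M. Li, On extensions of Myers' theorem, {\it Bull. London Math.
Soc.} 27 (1995), 392--396.

\bibitem{RT} P. Reiser and F. Tripaldi, Surgery and positive Bakry--\'Emery
Ricci curvature, arXiv:2410.18859.

\bibitem{WW} G. Wei and W. Wylie, Comparison geometry for the Bakry--Emery
Ricci tensor, {\it J. Differential Geom.} 83 (2009), 377--405.

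\bibitem{Wylie} W. Wylie, Complete shrinking Ricci solitons have finite
fundamental group, {\it Proc. Amer. Math. Soc.} 136 (2008), 1803--1806.

\end{thebibliography}

\end{document}
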